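\documentclass[10pt]{amsart}
\usepackage{mathtools,amssymb,enumitem}
\setenumerate[1]{label={\alph*)}}
\numberwithin{equation}{section}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Otwo}{\mathcal O_2}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Hb}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}

\title[Hyperbolic group $C^*$-algebras tensored with $\Otwo$]{Classifying hyperbolic group $C^*$-algebras up to $\Otwo$-stable isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
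Let $\Gamma$ and $\Lambda$ be ICC subgroups of hyperbolic groups. We show that $C^*_r(\Gamma)\otimes\Otwo\cong C^*_r(\Lambda)\otimes\Otwo$ if and only if the factors $L\Gamma$ and $L\Lambda$ are stably isomorphic. Groups with property (T) are included. The main step is that every singular representation of $L\Gamma$ is weakly nuclear on $C^*_r(\Gamma)$, which we deduce from $L^p$-estimates for Fourier multipliers.
\end{abstract}

\maketitle

\section{Introduction}

Kirchberg proved that $A\otimes\Otwo\cong\Otwo$ for every unital, separable, simple, nuclear $C^*$-algebra $A$ (\cite{KP}). Once nuclearity is dropped, tensoring with $\Otwo$ still removes all $K$-theory and all traces, but it no longer removes everything. This raises the problem of determining what is left, and the first case to consider is that of reduced group $C^*$-algebras: when are $C^*_r(\Gamma)\otimes\Otwo$ and $C^*_r(\Lambda)\otimes\Otwo$ isomorphic? We solve this problem for ICC hyperbolic groups and their ICC subgroups. What is left is exactly the group von Neumann algebra, up to amplification.

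\subsection*{Classification without nuclearity}
Phillips showed that $K$-theory does not classify separable, exact, simple, purely infinite $C^*$-algebras (\cite[\S4.3]{Ph}). His examples come from lattices in $\mathrm{Sp}(n,1)$ and are distinguished by their Cowling--Haagerup constants. Such invariants can tell algebras apart, but they do not produce isomorphisms. Isomorphism theorems outside the nuclear class are much scarcer; one for infinite reduced free products was obtained by Hirshberg and Phillips (\cite{HP}). We know of no published classification of the algebras $C^*_r(\Gamma)\otimes\Otwo$ for a class of non-amenable groups.

\subsection*{Passing from von Neumann algebras to $C^*$-algebras}
Following Schafhauser (\cite{Sch}), it has become common to solve a classification problem first in a von Neumann algebra, and to treat the remaining small error by an absorption theorem. The second step relies on nuclearity. In our situation, an isomorphism $L\Gamma\cong L\Lambda$ carries $C^*_r(\Gamma)$ into $C^*_r(\Lambda)$ up to errors supported on projections of small trace, and nothing is known about these projections. Neither algebra is nuclear. We show that $C^*_r(\Gamma)$ nevertheless becomes nuclear on \emph{all} small corners of $L\Gamma$, uniformly as the trace tends to zero.

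\subsection*{The main results}
This is best expressed through \emph{singular} representations of $L\Gamma$, meaning those with no non-zero normal subrepresentation.

\begin{mthm}[Singular representations]\label{A}
Let $\Gamma$ be a subgroup of a hyperbolic group, and let $\pi$ be a singular representation of $L\Gamma$. Then $a\otimes c\mapsto\pi(a)c$ is continuous for the minimal norm on $C^*_r(\Gamma)\odot\pi(L\Gamma)'$.
\end{mthm}

Equivalently, $C^*_r(\Gamma)\to\pi(L\Gamma)''$ is weakly nuclear. The statement resembles the Akemann--Ostrand property, but the second tensor factor is now a whole commutant, where the Akemann--Ostrand property only involves the right regular $C^*$-algebra. We use Theorem \ref{A} to lift equivalence bimodules from the factors to the $C^*$-algebras, which leads to the classification.

\begin{mthm}[Classification]\label{B}
Let $\Gamma$ and $\Lambda$ be infinite ICC groups, each a subgroup of some hyperbolic group. The following are equivalent:
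\begin{enumerate}
\item $C^*_r(\Gamma)\otimes\Otwo\cong C^*_r(\Lambda)\otimes\Otwo$;
\item $L\Gamma\mathbin{\bar\otimes}B(\ell^2)\cong L\Lambda\mathbin{\bar\otimes}B(\ell^2)$.
\end{enumerate}
\end{mthm}

No use is made of the Haagerup property, of $K$-amenability or of a free product decomposition. For free groups, known results on the factors give the following.

\begin{mcor}\label{C}
\begin{enumerate}
\item The algebras $C^*_r(\F_n)\otimes\Otwo$, $2\le n<\infty$, are all isomorphic to $C^*_r(\mathrm{PSL}_2(\mathbb Z))\otimes\Otwo$.
\item They are isomorphic to $C^*_r(\F_\infty)\otimes\Otwo$ if and only if $L\F_2\cong L\F_\infty$.
\end{enumerate}
\end{mcor}

Several ideas in the proof come from elsewhere. The $L^p$-estimates follow the Cotlar identity method which Mei and Ricard introduced for free groups (\cite{MR}; see also \cite{GPX}). For hyperbolic groups the identity has an error term, which we control by rapid decay. Sorting products by the amount of cancellation goes back to Haagerup and Buchholz (\cite{Ha,Bu}), and removing subexponential constants by taking powers is as in \cite{CHH}. The separation argument in Lemma \ref{HB} is a version of those in \cite{ADH,KR}. In \S\ref{s:O2} we adapt Kirchberg's $\Otwo$-stable techniques (see \cite{Ga}), using the scaling elements of \cite{BC}.

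\section{Preliminaries}

\subsection{Continuity for the minimal norm}
We write $\otimes$ for the minimal tensor product and c.p.\ for completely positive. Given a c.p.\ map $\varphi\colon A\to B(H)$ and a $C^*$-algebra $C\subseteq\varphi(A)'$, we call $(\varphi,C)$ \emph{min-continuous} if $\varphi\times\id\colon a\otimes c\mapsto\varphi(a)c$ extends continuously to $A\otimes C$. The extension is then positive. The property is preserved by precomposing $\varphi$ with a c.p.\ map. We recall the following from \cite[Chapters 3 and 9]{BO}.
\begin{itemize}
\item A von Neumann algebra $Q$ is injective if and only if it is semidiscrete, if and only if $(\id_Q,Q')$ is min-continuous.
\item An exact $C^*$-algebra $B$ is locally reflexive: the inclusion of a finite-dimensional operator system $V\subseteq B^{**}$ is a point-weak$^*$ limit of c.p.\ contractions $V\to B$. Hence if $\pi$ is a representation of $B$ and $(\pi,C)$ is min-continuous, the same holds for the normal extension of $\pi$ to $B^{**}$.
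\end{itemize}

Given a $*$-homomorphism $\sigma\colon A\to D$, we call the finite sums $a\mapsto\sum_ix_i^*\sigma(a)x_i$ with $x_i\in D$ the \emph{inner} maps $A\to D$.

\begin{lemma}\label{HB}
Let $A$ and $D$ be unital $C^*$-algebras with $A$ simple, and let $\sigma\colon A\to D$ be a $*$-homomorphism with $\sigma(1)$ full. Represent $Q=D^{**}$ universally. Let $\Phi\colon A\to Q$ be c.p., and let $r\in Q$ be a central projection such that
\begin{enumerate}
\item $r\Phi$ is a point-weak$^*$ limit of inner maps $A\to Q$;
\item $((1-r)\Phi,Q')$ is min-continuous.
\end{enumerate}
Then $\Phi$ is a point-weak$^*$ limit of inner maps $A\to D$. If $\Phi(A)\subseteq D$, it is a point-norm limit of such maps.
\end{lemma}
\begin{proof}
The inner maps $A\to D$ form a convex cone. Let $L(\Psi)=\sum_{s=1}^n\omega_s(\Psi(a_s))$, with $a_s\in A$ and $\omega_s\in D^*$ self-adjoint, be non-negative on this cone. By the Hahn--Banach theorem it suffices to show that $L(\Phi)\ge0$.

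Choose a vector $\xi$ representing $\sum_s(\omega_s^++\omega_s^-)$, and let $e\in Q'$ be the projection onto $\overline{D\xi}$. There are self-adjoint $c_s\in eQ'e$ with $\omega_s=\ip{\xi}{\cdot\,c_s\xi}$. Put $z=\sum_sa_s\otimes c_s$. Then
\[
L(x^*\sigma(\cdot)x)=\ip{x\xi}{(\sigma\times\id)(z)x\xi}\qquad(x\in Q).
\]
Letting $x$ range over $D$ shows that $(\sigma\times\id)(z)\ge0$. Letting it range over $Q$ then gives $L(r\Phi)\ge0$. As $A$ is simple and unital and $\sigma(1)$ is full, $\sigma\times\id$ is injective on $A\odot Q'$. The norm it defines therefore dominates the minimal one, so $z\ge0$ in $A\otimes Q'$. By b), $L((1-r)\Phi)\ge0$. The last assertion follows by convexity.
\end{proof}

\subsection{Correspondences}
Inner products are linear in the second variable. For unital $C^*$-algebras $A$ and $B$, an \emph{$A$-$B$ correspondence} is a countably generated Hilbert $B$-module $E$ with a unital left action of $A$. Its \emph{coefficients} are the maps
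\[
A\to M_n(B),\qquad a\mapsto[\ip{\xi_i}{a\xi_j}]_{i,j}\qquad(\xi_1,\dots,\xi_n\in E).
\]
Every c.p.\ map $A\to M_n(B)$ arises in this way from a correspondence generated by the $\xi_i$. We write $E\prec F$ if every coefficient of $E$ is a point-norm limit of coefficients of the infinite multiple $F^\infty$, and $E\sim F$ if $E\prec F\prec E$. It is enough to check this on generating vectors. It follows that $\prec$ is transitive and is preserved by interior and exterior tensor products.

\begin{defn}
We call $A$ and $B$ \emph{weakly equivalent} if there are an $A$-$B$ correspondence $E$ and a $B$-$A$ correspondence $E'$ with $E\otimes_BE'\sim A$ and $E'\otimes_AE\sim B$.
\end{defn}

This is an equivalence relation.

\subsection{Hyperbolic groups}\label{s:hyp}
Let $\Gamma$ be hyperbolic, with a finite symmetric generating set $\Sigma$ and word length $|\cdot|$. The Gromov product $(g|h)=\frac12(|g|+|h|-|g^{-1}h|)$ satisfies $(g|k)\ge\min\{(g|h),(h|k)\}-\delta$ for some $\delta\geq0$. The letter $K$ denotes constants depending only on $(\Gamma,\Sigma)$. We write $u_g$ for the canonical unitaries. We need the following facts.
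\begin{enumerate}[label=(H\arabic*)]
\item There is a polynomial $P$ with $\|a\|\le P(n)\|a\|_2$ for all $a\in\C\Gamma$ supported in the ball of radius $n$ (\cite{dlH}).
\item Each element has a unique ShortLex geodesic word, its \emph{normal form}. These words form a regular language which is closed under taking subwords (\cite{Ep}). Sort the normal forms of length $i+m+j$ by the states of an automaton after $i$ and $i+m$ letters. This writes them as a disjoint union of at most $K$ sets of the form $XGY$, where $X,G,Y$ are sets of normal forms of lengths $i,m,j$.
\item There are $\alpha>0$ and a symmetric function $\varrho$ on $\Gamma\times\Gamma$ which satisfies the triangle inequality and $\frac12e^{-\alpha(g|h)}\le\varrho(g,h)\le e^{-\alpha(g|h)}$. This is the chain construction of visual metrics (\cite[Chapter 7]{GH}).
\item Given $h$, $j$ and $R$, the set of $v$ with $|v|=j$ and $(h|v)\ge j-R$ has diameter at most $2R+2\delta$. This is immediate from hyperbolicity.
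\end{enumerate}
We call $f\colon\Gamma\to\C$ \emph{H\"older} if $|f(g)-f(h)|\le Ce^{-\alpha(g|h)}$ for some $C$. These functions are bounded, and form a $*$-algebra which is invariant under left translation. Composing $e^{\alpha t}\varrho(\cdot,v)$ with a Lipschitz cut-off gives, for $v\in\Gamma$ and $t\in\mathbb R$, a H\"older function $\chi_{v,t}\colon\Gamma\to[0,1]$ with
\begin{equation}\label{cut}
\chi_{v,t}(h)=1\ \text{ if }(h|v)\ge t,\qquad\chi_{v,t}(h)=0\ \text{ if }(h|v)\le t-K_0,
\end{equation}
where $K_0=\alpha^{-1}\log4$.

Now let $\Gamma$ be a subgroup of a hyperbolic group and $A=C^*_r(\Gamma)$. Then $\Gamma$ is exact and has the Akemann--Ostrand property: the left and right actions on $\ell^2\Gamma$ define a representation of $A\otimes A^\op$ modulo the compact operators (\cite[\S5.3]{BO}). It is weakly amenable (\cite{Oz}). If it is infinite and ICC, then it is non-amenable and $A$ is simple (\cite{DGO}).

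\section{Singular representations}

In \S\ref{s:mult} and \S\ref{s:conc}, $\Gamma$ is hyperbolic and $M=L\Gamma$, with trace $\tau$. For an $n\times k$ matrix $x$ over $M$, put $\|x\|_p=(\Tr\otimes\tau)((xx^*)^{p/2})^{1/p}$, and let $L^p_{n,k}$ be the completion. It is essential that no constant below depends on the number $k$ of columns.

\subsection{H\"older multipliers}\label{s:mult}
Write $m_f$ for the Fourier multiplier $u_g\mapsto f(g)u_g$. The operators $x\mapsto m_f(u_sx)$, with $f$ H\"older and $s\in\Gamma$, span a $*$-algebra $\mathcal L\subseteq B(\ell^2\Gamma)$. Matrices over $\mathcal L$ act from the left on matrices over $\ell^2\Gamma$.

\begin{prop}\label{Lp}
Let $T\in M_{n,n'}(\mathcal L)$, with Hilbert space norm $\|T\|$, and let $p\in\{2,4,8,\dots\}$. There is a constant $C=C(T,p)$ such that
\[
\|Tx\|_p\le p^2\|T\|\|x\|_p+C\|x\|_2\qquad(k\in\mathbb N,\ x\in L^p_{n',k}).
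\]
\end{prop}
\begin{proof}
We may assume that $\|T\|=1$ and that $x$ has entries in $\C\Gamma$. Put $y=Tx$ and $T^\sharp w=(T(w^*))^*$. Define $R\in M_n(\C\Gamma)$ by
\begin{equation}\label{cotlar}
yy^*=T(xy^*)+T^\sharp(yx^*)-TT^\sharp(xx^*)+R.
\end{equation}
We claim that $\|R\|\le C\|x\|_2^2$ in operator norm.

Expand \eqref{cotlar} sesquilinearly in $T$ and in $x$. Consider the contribution of $m_f(u_s\,\cdot)$ acting on an entry $v$ of $x$, together with $m_{f'}(u_{s'}\,\cdot)$ acting on an entry $v'$ in the same column. For $g,h\in\Gamma$ put $g'=sg$, $h'=s'h$ and $t=g'h'^{-1}$. The contribution is $\sum_{g,h}\rho(g,h)\hat v(g)\overline{\hat v'(h)}u_t$, where
\[
\rho(g,h)=\big(f(g')-f(t)\big)\overline{\big(f'(h')-f'(t^{-1})\big)}+f(t)\overline{\big(f'(t^{-1}s)-f'(t^{-1})\big)}.
\]
Since $(g'|t)+(h'|t^{-1})=|t|$ and $(t^{-1}s|t^{-1})\ge|t|-|s|$, we have $|\rho(g,h)|\le Ce^{-\alpha|t|}$. The Fourier coefficient at $t$ is therefore at most $Ce^{-\alpha|t|}\psi(t)$ in modulus, where $\psi$ is a matrix coefficient of the regular representation given by vectors of norms $\|v\|_2$ and $\|v'\|_2$.

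By (H1) and duality, the restriction of $\psi$ to the sphere of radius $j$ has $\ell^2$-norm at most $P(j)\|v\|_2\|v'\|_2$. By (H1) again, the contribution has operator norm at most $C\sum_jP(j)^2e^{-\alpha j}\|v\|_2\|v'\|_2$. Summing over the columns with the Cauchy--Schwarz inequality proves the claim.

The proposition holds for $p=2$ with $C=0$. If it holds for $p$, then \eqref{cotlar} and H\"older's inequality give
\[
\|y\|_{2p}^2\le2p^2\|x\|_{2p}\|y\|_{2p}+p^4\|x\|_{2p}^2+C'(\|x\|_4^2+\|y\|_4^2)+C''\|x\|_2^2,
\]
with $C'=0$ if $p=2$. If $p>2$, then $\|w\|_4\le\kappa\|w\|_{2p}+C_\kappa\|w\|_2$ for every $\kappa>0$, and we have $\|y\|_2\le\|x\|_2$. The first term on the right is at most $\frac12\|y\|_{2p}^2+2p^4\|x\|_{2p}^2$. Taking $\kappa$ small, we obtain $\|y\|_{2p}^2\le16p^4\|x\|_{2p}^2+C\|x\|_2^2$. This is the assertion for $2p$.
\end{proof}

\subsection{Concentrated sequences}\label{s:conc}

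\begin{defn}
A sequence of rows $x_\nu\in L^2_{1,k_\nu}$ is \emph{concentrated} if it is bounded in $L^2$ and $\|x_\nu\|_{4/3}\to0$.
\end{defn}

A bounded sequence is concentrated if and only if $\|x_\nu-q_\nu x_\nu\|_2\to0$ for some projections $q_\nu\in M$ with $\tau(q_\nu)\to0$. One direction is H\"older's inequality. For the other, take $q_\nu=1_{[1,R_\nu]}(x_\nu x_\nu^*)$ with $R_\nu$ large.

Concentrated sequences are preserved by left multiplication by $M$, by right multiplication by bounded sequences of matrices, and by concatenation of finitely many rows. They are also preserved by H\"older multipliers. Indeed, these are bounded on $L^4_{1,k}$ uniformly in $k$ by Proposition \ref{Lp}, and hence on $L^{4/3}_{1,k}$ by duality. We will often suppress the index $\nu$.

The next lemma handles products with little cancellation. Put $K_1=K_0+\delta+1$.

\begin{lemma}\label{reduced}
Let $G\subseteq\Gamma$ consist of elements of one fixed length. Let $(x_\nu)$ and $(y_\nu)$ be concentrated sequences of norm at most $1$, with Fourier supports in
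\[
\{h:(h|g)\le K_1\text{ for all }g\in G\}\quad\text{and}\quad\{h:(h|g^{-1})\le K_1\text{ for all }g\in G\}
\]
respectively. Let $c_{g,\nu}$ be matrices over $M$ of matching sizes, with $\sum_gc_{g,\nu}^*c_{g,\nu}\le1$ and $\sum_gc_{g,\nu}c_{g,\nu}^*\le1$. Then for $p\in\{4,8,\dots\}$,
\[
\limsup_\nu\Big|\sum_{g\in G}\ip{x_\nu}{u_gy_\nu c_{g,\nu}}\Big|\le Kp^4|G|^{1/p}.
\]
\end{lemma}
\begin{proof}
Put $f=\prod_{g\in G}(1-\chi_{g^{-1},K_0+K_1})$ and $f'=\prod_{g\in G}(1-\chi_{g,K_0+K_1})$. Then $m_fy=y$ and $m_{f'}x=x$. The sum thus equals $\ip{x}{Sy}$, where
\[
Sw=m_{f'}\Big(\sum_gu_g(m_fw)c_g\Big).
\]
If $f(g^{-1}h)\ne0$, then $(h|g)=|g|-(g^{-1}h|g^{-1})>|g|-K_0-K_1$. By (H4), $\sum_gf(g^{-1}h)^2\le K$ for all $h$. Hence the row $T=(u_gm_f)_{g\in G}$ over $\mathcal L$ has norm at most $K$.

Now $\sum_gu_g(m_fw)c_g$ is the product of $T(1_{|G|}\otimes w)$ with the contractive column $(c_g)_g$, and $\|1_{|G|}\otimes w\|_p=|G|^{1/p}\|w\|_p$. Applying Proposition \ref{Lp} to $T$ and to $m_{f'}$ gives
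\begin{equation}\label{S}
\|Sw\|_p\le Kp^4|G|^{1/p}\|w\|_p+C\|w\|_2,
\end{equation}
with $C$ independent of $\nu$. By symmetry, the adjoint $S^*w=m_f(\sum_gu_g^*(m_{f'}w)c_g^*)$ satisfies the same estimate.

After cutting by the spectral projections described above and normalizing, we may assume that $\|x\|_2=\|y\|_2=1$, and that $xx^*$ and $yy^*$ are bounded and invertible on their supports, which have trace at most $\vartheta_\nu\to0$. With $\gamma=\frac1p-\frac12$, consider the entire function
\[
\zeta\mapsto\ip{(xx^*)^{-\gamma\bar\zeta}x}{S((yy^*)^{\gamma\zeta}y)}.
\]
It is bounded on the strip $|\mathrm{Re}\,\zeta|\le1$. If $\mathrm{Re}\,\zeta=1$, the vector $(yy^*)^{\gamma\zeta}y$ has $L^p$-norm $1$ and $L^2$-norm at most $\vartheta_\nu^{-\gamma}$, while the other vector has norm $1$ in the dual of $L^p$. If $\mathrm{Re}\,\zeta=-1$, the roles are exchanged. By \eqref{S} for $S$ and $S^*$ and the three lines theorem,
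\[
|\ip{x}{Sy}|\le Kp^4|G|^{1/p}+C\vartheta_\nu^{-\gamma}.
\]
The last term tends to zero.
\end{proof}

\begin{prop}\label{conc}
Let $F\subseteq\Gamma$ be finite, and let $c_{g,\nu}\in M_{k_\nu}(M)$ satisfy $\|\sum_{g\in F}u_g\otimes c_{g,\nu}^\op\|_{\min}\le1$. If $\xi_\nu,\eta_\nu\in L^2_{1,k_\nu}$ are concentrated sequences of norm at most $1$, then
\begin{equation}\label{goal}
\limsup_\nu\Big|\sum_{g\in F}\ip{\eta_\nu}{u_g\xi_\nu c_{g,\nu}}\Big|\le1.
\end{equation}
\end{prop}
\begin{proof}
Regard $z=\sum_gu_g\otimes c_g^\op$ as an element of $\C\Gamma\odot(\prod_\nu M_{k_\nu}(M))^\op$, with $c_g=0$ for $g\notin F$. Let $\|z\|_c$ be the supremum of the left side of \eqref{goal} over all $(\xi_\nu)$ and $(\eta_\nu)$. This is a $C^*$-seminorm, since the algebra preserves concentrated sequences. Suppose that $F$ lies in the ball of radius $\ell$. We will show that
\begin{equation}\label{subexp}
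\|z\|_c\le Kp^4(\ell+1)^3|\Sigma|^{\ell/p}\qquad(p=4,8,\dots).
\end{equation}
Applying this to $(z^*z)^n$ and letting $n\to\infty$ gives $\|z\|_c\le|\Sigma|^{\ell/p}$. Letting $p\to\infty$ then finishes the proof.

We first construct partitions of unity which measure cancellation. Let $e=v_0,\dots,v_j=v$ be the path traced by the normal form of $v$, and set
\[
\Pi_v=\prod_{i=0}^j\chi_{v_i,i-\delta},\qquad\Delta_v=\Pi_{v_{j-1}}-\Pi_v\quad(j\ge1).
\]
Here $\Pi_e=1$. If $\Pi_v(h)\ne0$ or $\Delta_v(h)\ne0$, then $(h|v)\ge|v|-K_1$ by \eqref{cut}. So (H4) gives
\begin{equation}\label{overlap}
\sum_{|v|=j}\Pi_v^2\le K,\qquad\sum_{|v|=j}\Delta_v^2\le K.
\end{equation}
Suppose that $\Delta_v(h)\ne0$ and $|vg|=|v|+|g|$. Then $(h|v)<|v|-\delta$ and $(vg|v)=|v|$, so $(h|vg)<|v|$ by hyperbolicity. Consequently
\begin{equation}\label{support}
(v^{-1}h|g)=(h|vg)-(h|v)\le K_1.
\end{equation}
Define $\Pi'_v$ and $\Delta'_v$ in the same way, using the path from $e$ to $v^{-1}$ obtained by reading the normal form of $v$ backwards. They satisfy \eqref{overlap}. Moreover, $(vh|g^{-1})\le K_1$ whenever $\Delta'_v(h)\ne0$ and $|gv|=|g|+|v|$.

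Consider a normal form of length $n$, with prefixes $a_i$ and suffixes $b_j$ indexed by their lengths. Telescoping twice gives the following identity of functions on $\Gamma\times\Gamma$:
\[
1=\Pi_{a_n}\otimes\Pi'_e+\sum_{i=1}^n\Delta_{a_i}\otimes\Pi'_{b_{n-i}}+\sum_{\substack{i,j\ge1\\i+j\le n}}\Delta_{a_i}\otimes\Delta'_{b_j}.
\]
Insert this in each term of \eqref{goal}, and use (H2). The sum splits into at most $K(\ell+1)^3$ expressions
\begin{equation}\label{piece}
\sum_{a\in X}\sum_{g\in G}\sum_{b\in Y}\ip{m_{\Theta_a}\eta}{u_{agb}(m_{\Theta'_b}\xi)c_{agb}}.
\end{equation}
Here $XGY$ is a set as in (H2), $\Theta\in\{\Pi,\Delta\}$ and $\Theta'\in\{\Pi',\Delta'\}$. Either $G=\{e\}$, or $\Theta=\Delta$ and $\Theta'=\Delta'$.

Form the rows $x=(u_a^*m_{\Theta_a}\eta)_{a\in X}$ and $y=(u_bm_{\Theta'_b}\xi)_{b\in Y}$, and the matrices $\mathbf c_g=[c_{agb}]_{b\in Y,a\in X}$. Then \eqref{piece} equals $\sum_{g\in G}\ip{x}{u_gy\mathbf c_g}$. The sequences $x$ and $y$ are concentrated, and have norm at most $K$ by \eqref{overlap}.

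Passing to opposite algebras shows that $\sum_gu_{g^{-1}}\otimes c_g$ is a contraction. Its matrix entry at $(\delta_{t^{-1}},\delta_s)$ is $c_{st}$. Hence every submatrix of $[c_{st}]_{t,s\in\Gamma}$ is a contraction. Multiplication is injective on $X\times G$ and on $G\times Y$, so both the row and the column formed by the $\mathbf c_g$ are such submatrices.

If $G=\{e\}$, it follows directly that \eqref{piece} is bounded by $K$. Otherwise \eqref{support} and its primed version show that Lemma \ref{reduced} applies. The limit superior of the modulus of \eqref{piece} is then at most $Kp^4|\Sigma|^{\ell/p}$. This proves \eqref{subexp}.
\end{proof}

\subsection{From small corners to singular representations}
We use a theorem of Kirchberg (\cite{Ki}; see also \cite[Chapter 9]{Pi}): for a von Neumann algebra $M$, the maximal norm on $M\odot C^*(\F_\infty)$ is the supremum over the representations which are normal on $M$.

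\begin{proof}[Proof of Theorem \ref{A}]
Let $M=L\Gamma$, and let $z\in\C\Gamma\odot C^*(\F_\infty)$ have minimal norm at most $1$. We claim that for each $\eps>0$ there is $\vartheta>0$ such that
\begin{equation}\label{corner}
\|(q\otimes1)z(q\otimes1)\|_{M\otimes_{\max}C^*(\F_\infty)}\le1+\eps
\end{equation}
for all projections $q\in M$ with $\tau(q)<\vartheta$.

Otherwise, by Kirchberg's theorem, the inequality fails in representations which are normal on $M$, for projections $q_\nu$ with $\tau(q_\nu)\to0$. Each of these embeds in a space of rows over $L^2(M)$, on which the commutant of $M$ acts by right multiplication by matrices over $M$. Compressing to finitely many columns is a complete contraction on this commutant. We thus obtain matrices $c_{g,\nu}$ and rows $\xi_\nu=q_\nu\xi_\nu$, $\eta_\nu=q_\nu\eta_\nu$ which contradict Proposition \ref{conc} for the ambient hyperbolic group.

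Let $\rho\colon C^*(\F_\infty)\to\pi(M)'$ be a unital $*$-homomorphism, and let $\xi,\eta$ be unit vectors. The sum of their vector states is singular on $M$. It therefore vanishes on a family of orthogonal projections with sum $1$ (\cite[Theorem III.3.8]{Ta}). Hence there is a projection $q$ with $\tau(q)<\vartheta$ such that $\pi(q)$ fixes $\xi$ and $\eta$. By \eqref{corner}, $|\ip{\eta}{(\pi\times\rho)(z)\xi}|\le1+\eps$.

So $\pi\times\rho$ is continuous on $C^*_r(\Gamma)\otimes C^*(\F_\infty)$. By exactness it descends to $C^*_r(\Gamma)\otimes\rho(C^*(\F_\infty))$. Every finite subset of $\pi(M)'$ lies in the range of some $\rho$, which completes the proof.
\end{proof}

We also need the corresponding fact about the bidual. It uses the theorem that a von Neumann subalgebra which is the range of a completely bounded projection is the range of a conditional expectation (\cite{CS}; see also \cite[Chapters 22 and 23]{Pi}).

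\begin{lemma}\label{bidual}
Let $\Gamma$ be a subgroup of a hyperbolic group and $A=C^*_r(\Gamma)$. Write $A^{**}=L\Gamma\oplus P_A$, where the first summand comes from the regular representation. Then $P_A$ is injective.
\end{lemma}
\begin{proof}
Let $M=L\Gamma$. Weak amenability gives finitely supported multipliers $M\to A$ with bounded cb-norms, converging pointwise to the identity on $A$. A cluster point $M\to A^{**}$ extends to a completely bounded projection $M^{**}\to A^{**}$. Hence there is a conditional expectation $M^{**}\to A^{**}$. This gives a unital c.p.\ map $\mathcal E\colon M\to P_A\subseteq B(H)$ extending the canonical map $\sigma\colon A\to P_A$.

Let $(\pi,V)$ be the minimal Stinespring dilation of $\mathcal E$. There is a $*$-homomorphism $\rho\colon P_A'\to\pi(M)'$ with $\mathcal E(x)c=V^*\pi(x)\rho(c)V$ (\cite[\S1.5]{BO}). The isometry $V$ intertwines $\sigma$ with $\pi|_A$. As $\sigma$ is disjoint from the regular representation, the range of $V$ lies in the singular part of $\pi$. By Theorem \ref{A}, $(\sigma,P_A')$ is min-continuous. By local reflexivity, so is $(\id_{P_A},P_A')$.
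\end{proof}

Theorem \ref{A} and Lemma \ref{bidual} pass at once to $M_n(C^*_r(\Gamma))\subseteq M_n(L\Gamma)$.

\section{Lifting equivalence bimodules}

In this section $\Gamma$ and $\Lambda$ are as in Theorem \ref{B}, and we assume condition b). Put $A=C^*_r(\Gamma)$, $B=C^*_r(\Lambda)$, $M=L\Gamma$ and $N=L\Lambda$. There are a $\mathrm{II}_1$ factor $D$ and projections $p,q\in D$ with $M=pDp$ and $N=qDq$.

We call a map $A\to M_n(N)$ \emph{inner} if it is a finite sum of maps $a\mapsto[x_i^*ax_j]_{i,j}$ with $x_i\in pDq$. Let $\mathcal C_n(A,B)$ be the set of c.p.\ maps $A\to M_n(B)$ which are point-norm limits of inner maps. Define $\mathcal C_n(B,A)$ symmetrically. There is no assumption on the position of $A$ relative to $B$, so it is not clear in advance that these sets contain any non-nuclear map.

\begin{lemma}\label{lift}
Let $\Phi\colon A\to M_n(B)^{**}=M_n(N)\oplus M_n(P_B)$ be a c.p.\ map whose first component is inner. Then $\Phi$ is a point-weak$^*$ limit of maps in $\mathcal C_n(A,B)$.
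\end{lemma}
\begin{proof}
Replacing $D$, $p$, $q$ and $B$ by $M_n(D)$, $p\oplus0$, $1_n\otimes q$ and $M_n(B)$, we may omit $n$ from the notation. Call the maps $\Phi$ in the statement \emph{admissible}.

View $B^{**}$ inside $N^{**}=qD^{**}q$, and let $r\in D^{**}$ be the central projection supporting the normal functionals on $D$. Then $r\Phi$ is the first component of $\Phi$, so it is inner. The representation of $N$ on the range of $(1-r)q$ is singular. By Theorem \ref{A} and local reflexivity of $B$, the pair $((1-r)\Phi,(D^{**})')$ is min-continuous. Lemma \ref{HB}, followed by compression by $q$, gives inner maps $\psi_\mu\colon A\to N$ converging to $\Phi$ point-weak$^*$ in $N^{**}$.

Let $F\subseteq A$ be a finite self-adjoint set containing $1$, let $V$ be its span, and let $\eps>0$. Local reflexivity gives c.p.\ maps $\varphi_\mu\colon V\to B$ converging to $\Phi|_V$ point-weak$^*$. We may use the same index set. Then $\varphi_\mu(a)-\psi_\mu(a)\to0$ weakly in the Banach space $N$. Passing to convex combinations, we find a c.p.\ map $\varphi\colon V\to B$, as weak$^*$-close to $\Phi|_V$ as we wish, and an inner map $\psi$ with
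\begin{equation}\label{near}
\|\varphi(a)-\psi(a)\|<\eps\qquad(a\in F).
\end{equation}
Suppose in addition that $\|\Phi(a)-\varphi_0(a)\|\le\eps_0$ for $a$ in a subset $F_0\subseteq F$, where $\varphi_0(a)\in B$ and $\eps_0>0$. By Goldstine's theorem, $\Phi(a)-\varphi_0(a)$ is the weak$^*$ limit of a net in the $\eps_0$-ball of $B$. Including these nets in the convexity argument, we can also arrange that $\|\varphi(a)-\varphi_0(a)\|<2\eps_0$ on $F_0$.

By Lemma \ref{bidual}, the $P_B$-component of $\varphi$ extends to a c.p.\ map $\varphi'\colon A\to P_B$. The map $\psi\oplus\varphi'$ is admissible, and by \eqref{near} it is within $\eps$ of $\varphi$ on $F$. We can therefore repeat the construction with $\psi\oplus\varphi'$ in place of $\Phi$, and with $\varphi$ in place of $\varphi_0$.

Do this along sets $F=F_1\subseteq F_2\subseteq\cdots$ with dense span, using the tolerances $2^{-k}\eps$. The resulting maps $\varphi_k$ converge pointwise in norm on $\bigcup_kF_k$. The limit extends to a c.p.\ map $A\to B$ which is within $2\eps$ of $\varphi_1$ on $F$. It is also the point-norm limit of the inner maps $\psi_k$, which are uniformly bounded since $1\in F$.
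\end{proof}

\begin{prop}\label{weak}
The $C^*$-algebras $A$ and $B$ are weakly equivalent.
\end{prop}
\begin{proof}
Choose a countable point-norm dense subset of each $\mathcal C_n(A,B)$, and let $E$ be the direct sum of the correspondences they generate. All coefficients of $E$ lie in the sets $\mathcal C_n(A,B)$, because $pDq$ is an $A$-$B$ bimodule. Define $E'$ symmetrically. It suffices to prove that $E\otimes_BE'\sim A$.

A tuple of elementary tensors $\xi_i\otimes\xi_i'$ has the coefficient
\begin{equation}\label{comp}
\Phi(a)=\big[\psi(\varphi(a)_{ij})_{ij}\big]_{i,j},
\end{equation}
where $\varphi\in\mathcal C_n(A,B)$ and $\psi\in\mathcal C_n(B,A)$. Approximate first $\psi$ and then $\varphi$ by inner maps. This exhibits $\Phi$ as a point-norm limit of sums of maps $a\mapsto[y_i^*ay_j]$ with $y_i\in M$. Now apply Lemma \ref{HB} to the corner embedding $A\to M_n(A)$, with $r$ the unit of $M_n(M)$. Condition b) holds because $M_n(P_A)$ is injective. So the $y_i$ can be taken in $A$, and $E\otimes_BE'\prec A$.

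For the reverse, choose $x_1,\dots,x_n\in pDq$ with $\sum_ix_ix_i^*=p$. Choose c.p.\ maps $\beta_1\colon A\to M_n$ and $\beta_2\colon M_n\to P_A$ whose composition is point-weak$^*$ close to the canonical map. This is possible since $P_A$ is semidiscrete, and padding with zeros lets us use the same $n$. Let $\omega$ be a pure state of $B$. Its normal extension vanishes on the summand $N$. Define
\[
\Phi(a)=[x_i^*ax_j]\oplus\beta_1(a)\in M_n(B)^{**},\qquad\Psi(b)=[x_ibx_j^*]\oplus\omega(b)[\beta_2(e_{ij})]\in M_n(A)^{**}.
\]
These maps are c.p., and the normal extension of $\Psi$ satisfies
\[
\sum_{i,j}\Psi(\Phi(a)_{ij})_{ij}=a\oplus\beta_2\beta_1(a)\in M\oplus P_A.
\]
Use Lemma \ref{lift} to approximate first $\Phi$ and then $\Psi$. By \eqref{comp}, $\id_A$ is a point-weak limit of coefficients of vectors $\sum_i\xi_i\otimes\xi_i'$. By convexity, $A\prec E\otimes_BE'$.
\end{proof}

\section{Classification}

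We first show that weak equivalence is the same as $\Otwo$-stable isomorphism. We then recover the group factor from the weak equivalence class.

\subsection{Existence and uniqueness}\label{s:O2}
We use the following standard facts (see \cite{Ro}). Let $B\cong B\otimes\Otwo$ be unital, separable and simple. Then $B$ is purely infinite and $K_0(B)=0$, so all non-zero projections in $B\otimes\mathcal K$ are equivalent. It contains approximately central unital copies of $\Otwo$. In particular, a map $b\mapsto\sum_ix_i^*bx_i$ is a point-norm limit of maps $b\mapsto y^*by$: take $y=\sum_is_ix_i$, with approximately central isometries $s_i$ having orthogonal ranges. We write $B_\infty=\ell^\infty(B)/c_0(B)$.

\begin{lemma}[Uniqueness]\label{uniq}
Let $B$ be as above, let $A$ be unital and separable, and let $\varphi,\psi\colon A\to B_\infty$ be unital $*$-homomorphisms. Suppose that $v^*\varphi(\cdot)v=\psi$ and $w^*\psi(\cdot)w=\varphi$ for some $v,w\in B_\infty$. Then $\varphi$ and $\psi$ are unitarily equivalent.
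\end{lemma}
\begin{proof}
Since both maps are multiplicative, $v$ and $w$ are isometric intertwiners. So the projections $1\oplus0$ and $0\oplus1$ in $M_2(B_\infty)\cap(\varphi\oplus\psi)(A)'$ are subequivalent to each other, and hence full. Both corners contain $\Otwo$ unitally. The two projections are thus properly infinite with trivial $K_0$-class, so they are equivalent by \cite[Proposition 4.1.4]{Ro}. A partial isometry between them is the required unitary.
\end{proof}

\begin{lemma}[Existence]\label{exist}
Let $A$ and $B$ be unital, separable, simple and $\Otwo$-stable, and let $(E,E')$ be a weak equivalence between them. There is a unital $*$-homomorphism $\varphi\colon A\to B$ whose associated correspondence ${}_\varphi B$ satisfies ${}_\varphi B\sim E$.
\end{lemma}
\begin{proof}
Replace $E$ by $E^\infty$, so that $E\cong\ell^2(B)$ as a Hilbert module. Call $\xi\in E$ a unit vector if $\ip\xi\xi=1$, and put $\varphi_\xi=\ip{\xi}{\cdot\,\xi}$. Write $\theta_{\xi,\eta}=\xi\ip{\eta}{\cdot}$. Every non-zero projection in $\mathcal K(E)$ equals $\theta_{\xi,\xi}$ for a unit vector $\xi$, and $\mathcal K(E)$ has an approximate unit of projections.

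Let $\mathcal S$ be the point-norm closure of the maps $\varphi_\xi$. Give it the complete metric $d(\varphi,\psi)=\sum_k2^{-k}\|\varphi(a_k)-\psi(a_k)\|$, where $(a_k)$ is dense in the unit ball of $A$. Put
\[
\kappa(\varphi)=\sup_{\chi\in\mathcal S}\ \inf_yd(y^*\varphi(\cdot)y,\chi),
\]
where $y$ ranges over the isometries of $B$. The function $\kappa$ is continuous, and $\kappa(\varphi)\le\kappa(y^*\varphi(\cdot)y)$ for every isometry $y$. It suffices to find a $*$-homomorphism $\varphi\in\mathcal S$ with $\kappa(\varphi)=0$.

\emph{Step 1: there are unit vectors $\xi_n$ with $\kappa(\varphi_{\xi_n})\to0$.} Since $A\prec E\otimes_BE'$, some vector in $E\otimes_BE'$ has its coefficient close to $\id_A$ on a given finite set containing $1$. Applying a large projection $\theta_{\xi,\xi}\otimes1$, we may assume that this vector is $\xi\otimes\xi'$. Thus $\psi\circ\varphi_\xi$ is close to $\id_A$, where $\psi=\ip{\xi'}{\cdot\,\xi'}$.

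Let $\eta$ be any unit vector. The map $\varphi_\eta\circ\psi$ is a coefficient of $E'\otimes_AE\prec B$, so it is a point-norm limit of maps $b\mapsto y^*by$. For a suitable $y$, the map $y^*\varphi_\xi(\cdot)y$ is therefore close to $\varphi_\eta$, with an error independent of $\eta$. In particular, $y$ is close to an isometry.

\emph{Step 2: the maps can be taken asymptotically multiplicative.} We work in $\mathcal K(E)_\infty$, on which $A$ acts by multipliers. Put $p_0=(\theta_{\xi_n,\xi_n})_n$. A quasicentral approximate unit gives a positive contraction $e\in\mathcal K(E)_\infty$ which commutes with $A$ and satisfies $ep_0=p_0$. Choose unit vectors $\eta_n$ such that $p_1=(\theta_{\eta_n,\eta_n})_n$ satisfies $p_1e=e$.

By Step 1, there are isometries $y_n$ with $d(\varphi_{\xi_ny_n},\varphi_{\eta_n})\to0$. Take sufficiently central Cuntz isometries $s_{1,n},s_{2,n}\in B$, and let $w_k=(\theta_{\xi_ns_{k,n}y_n,\eta_n})_n$. Then
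\[
p_0w_k=w_k,\qquad w_1^*w_2=0,\qquad w_k^*aw_k=p_1ap_1\quad(a\in A).
\]
The element $x=w_1e^{1/2}$ satisfies $ex=x$ and $x^*ax=ae$. Expanding $(ax-xa)^*(ax-xa)$ shows that $x$ commutes with $A$. So $v=x+(1-e)^{1/2}$ is an isometry commuting with $A$, and $p_2=1-vv^*$ is a projection in $\mathcal K(E)_\infty\cap A'$. As $v^*w_2=0$, we have $p_2w_2=w_2$.

Write $p_2=(\theta_{\zeta_n,\zeta_n})_n$ with unit vectors $\zeta_n$. The maps $\varphi_n=\varphi_{\zeta_n}$ are asymptotically multiplicative. With $t_n=\ip{\zeta_n}{w_{2,n}\xi_n}$, we have $t_n^*\varphi_n(a)t_n-\varphi_{\xi_n}(a)\to0$ for all $a\in A$. Hence $\kappa(\varphi_n)\to0$.

\emph{Step 3: convergence.} For any integers $m_n\ge n$, Lemma \ref{uniq} applies to $(\varphi_n)_n$ and $(\varphi_{m_n})_n$. Therefore
\[
\lim_{n\to\infty}\ \sup_{m\ge n}\ \inf_{u\text{ unitary}}d(u^*\varphi_m(\cdot)u,\varphi_n)=0.
\]
The metric is invariant under unitary conjugation. So a subsequence of $(\varphi_n)$, after conjugation by unitaries, is Cauchy in $\mathcal S$. Its limit is a $*$-homomorphism $\varphi$ with $\kappa(\varphi)=0$.
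\end{proof}

\begin{prop}\label{O2}
Two unital, separable, simple $C^*$-algebras $A$ and $B$ are weakly equivalent if and only if $A\otimes\Otwo\cong B\otimes\Otwo$.
\end{prop}
\begin{proof}
We first note that $\Otwo$ is weakly equivalent to $\C$. Choose a sequence of c.p.\ factorizations through matrix algebras approximating $\id_{\Otwo}$. Let $H$ be a separable unital representation of $\Otwo$ containing the Stinespring dilations of the maps into the matrix algebras. Then $\Otwo\prec H\otimes\Otwo$. Lemma \ref{HB} with $r=0$ gives $H\otimes\Otwo\prec\Otwo$, and clearly $\Otwo\otimes_{\Otwo}H\sim\C$. Taking exterior products, $A$ is weakly equivalent to $A\otimes\Otwo$. This proves the ``if'' part.

For the converse we may now assume that $A$ and $B$ are $\Otwo$-stable. Lemma \ref{exist} gives $\varphi\colon A\to B$ and $\psi\colon B\to A$ with ${}_{\psi\varphi}A\sim A$ and ${}_{\varphi\psi}B\sim B$. By the facts recalled above, $\psi\varphi$ and $\id_A$ satisfy the hypothesis of Lemma \ref{uniq}, so they are approximately unitarily equivalent. The same holds for $\varphi\psi$ and $\id_B$. Elliott's intertwining argument (\cite[Corollary 2.3.4]{Ro}) gives $A\cong B$.
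\end{proof}

\subsection{Recovering the factor}
A Hilbert space bimodule is \emph{weakly coarse} if its two actions form a min-continuous pair. For normal bimodules over our group factors, local reflexivity shows that it makes no difference whether this is tested on the factors or on the reduced $C^*$-algebras. A Connes tensor product of normal bimodules is weakly coarse as soon as one factor is (\cite{AD}).

We also recall a standard fact about normal $M$-$N$ bimodules over $\mathrm{II}_1$ factors. The bimodule $\Hb\otimes_N\overline\Hb$ is $L^2(Q)$, where $Q\supseteq M$ is the commutant of the right action on $\Hb$. In particular, it contains $L^2(M)$ if $\Hb\neq0$ has finite right dimension. Conversely, suppose that $\Hb\otimes_N\overline{\mathcal G}$ contains $L^2(M)$. Then $\Hb$ and $\mathcal G$ have isomorphic non-zero sub-bimodules of finite right dimension. To see this, take the polar decomposition of a central vector in the space $L^2(Q)$ associated with $\Hb\oplus\mathcal G$, and cut by a spectral projection.

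\begin{prop}\label{recover}
Let $\Gamma$ and $\Lambda$ be as in Theorem \ref{B}. If $A=C^*_r(\Gamma)$ and $B=C^*_r(\Lambda)$ are weakly equivalent, then $M=L\Gamma$ and $N=L\Lambda$ are stably isomorphic.
\end{prop}
\begin{proof}
The $A$-bimodule $L^2(M)$ is irreducible and not weakly coarse. By the Akemann--Ostrand property, the $C^*$-algebra generated by the two actions contains the compact operators, and the quotient is a quotient of $A\otimes A^\op$. This gives the following dichotomy, which also holds for $B$:
\begin{itemize}
\item[$(*)$] an $A$-bimodule weakly contained in $L^2(M)$ either contains $L^2(M)$ or is weakly coarse.
\end{itemize}

Let $(E,E')$ be a weak equivalence. Write $E\otimes_BL^2(N)=\Hb\oplus\mathcal R$, where $A$ acts on $\Hb$ through $M$ and on $\mathcal R$ through $P_A$. Similarly write $E'\otimes_AL^2(M)=\Hb'\oplus\mathcal R'$. Then
\[
E\otimes_BE'\otimes_AL^2(M)=(\Hb\otimes_N\Hb')\oplus(\mathcal R\otimes_N\Hb')\oplus(E\otimes_B\mathcal R').
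\]
The second summand and $\mathcal R'$ are weakly coarse by Lemma \ref{bidual}. So is the third summand, because its vector functionals are obtained from those of $\mathcal R'$ by composing with coefficients of $E$.

The left side and $L^2(M)$ weakly contain each other. Hence $\Hb\otimes_N\Hb'$ is weakly contained in $L^2(M)$ and is not weakly coarse. By symmetry, $\Hb'\otimes_M\Hb$ is weakly contained in $L^2(N)$. By $(*)$, $\Hb\otimes_N\Hb'$ contains $L^2(M)$. So there is a non-zero $\Hb_0\subseteq\Hb$ of finite right dimension with $\overline{\Hb_0}\subseteq\Hb'$.

The bimodule $\overline{\Hb_0}\otimes_M\Hb_0$ is not weakly coarse, since $\Hb_0\otimes_N\overline{\Hb_0}\otimes_M\Hb_0\otimes_N\overline{\Hb_0}$ contains $L^2(M)$. By $(*)$ it contains $L^2(N)$. Thus $\Hb_0$ has a non-zero sub-bimodule $\Hb_1$ with finite dimension on both sides, which we may take to be irreducible.

Let $Q$ be the commutant of the right action on $\Hb_1$. It is an amplification of $N$, and $M\subseteq Q$ is an irreducible subfactor of finite index. The $M$-bimodule $L^2(Q)\subseteq\Hb\otimes_N\Hb'$ is a finite sum of irreducible bimodules $\mathcal G$ of finite index. None of these is weakly coarse, as $\mathcal G\otimes_M\overline{\mathcal G}$ contains $L^2(M)$. By $(*)$, each is isomorphic to $L^2(M)$. Since $M'\cap Q=\C$, there is only one summand. Therefore $Q=M$.
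\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{O2}, condition a) says that $C^*_r(\Gamma)$ and $C^*_r(\Lambda)$ are weakly equivalent. This is equivalent to b) by Propositions \ref{weak} and \ref{recover}.
\end{proof}

\subsection{Free groups}
\begin{proof}[Proof of Corollary \ref{C}]
The groups involved are ICC and are subgroups of hyperbolic groups. The interpolated free group factors $L\F_t$, $1<t<\infty$, are amplifications of one another (\cite{Dy1,Ra2}), and $L(\mathrm{PSL}_2(\mathbb Z))\cong L\F_{7/6}$ (\cite{Dy2}). Theorem \ref{B} now gives a). Every finite amplification of $L\F_\infty$ is isomorphic to $L\F_\infty$ (\cite{Ra1}). So $L\F_2$ and $L\F_\infty$ are stably isomorphic if and only if they are isomorphic, which gives b).
\end{proof}

\end{document}
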